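\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\fix}{\mathrm{fix}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
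\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{The higher N\'eron--Severi groups of a very general complex variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a theorem of the base in every codimension. On a very general member of any family of smooth complex projective varieties, the Abel--Jacobi image is a free abelian group, modulo torsion and modulo the abelian and the constant parts of the intermediate Jacobian.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over $\C$. Write $\NS^r(X)$ for the group of codimension $r$ cycles modulo algebraic equivalence, and $\Griff^r(X)\subseteq \NS^r(X)$ for the subgroup of homologically trivial classes. For $r=1$ there is an exact sequence
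$$0\rightarrow \Pic^0(X)\rightarrow \Pic(X)\rightarrow \NS^1(X)\rightarrow 0,$$
in which the subgroup is an abelian variety and the quotient is finitely generated by the theorem of the base. Barbieri-Viale, Rosenschon and Srinivas \cite{BRS} use this sequence on the components of a smooth hypercovering to construct the Lefschetz 1-motive of a singular variety, and they prove a $(1,1)$-theorem in the seminormal case. The analogous construction for $r>1$, proposed by Barbieri-Viale \cite{BV}, involves the groups $\NS^r$. It runs into an old problem of Griffiths (see \cite[\S 2.1]{BV}): describe the subgroup of the intermediate Jacobian formed by the images of algebraic cycles.

The algebraically trivial cycles fill out an abelian subvariety. What remains is a countable quotient of $\Griff^r(X)$. It can be nonzero \cite{Gr}, and even of infinite rank \cite{Cl,Vo}, so the theorem of the base is false as it stands. Bloch and Esnault \cite{BE} found the first Griffiths groups which are not divisible, and Schoen \cite{Scho} found the first ones which are infinite modulo a prime $p$. For a very general abelian threefold, Rosenschon and Srinivas \cite{RS} proved that $\Griff^2(X)/p$ is infinite for almost all $p$, and Totaro \cite{To} proved it for all $p$. See \cite{Di,Sca} for further examples. All of these results concern particular varieties.

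Our main theorem describes the structure of the Abel--Jacobi image for an arbitrary family, in arbitrary codimension. Put $H=H^{2r-1}(X,\Q(r))$. For a rational Hodge structure $Q$ of weight $-1$, let
$$J(Q)=Q_{\C}/(F^0Q_{\C}+Q)=\Ext^1_{\mathrm{MHS}}(\Q,Q)$$
be its intermediate Jacobian modulo torsion. Let $H_{\ab}\subseteq H$ be the largest sub-Hodge structure of level $\leq 1$, that is, with $F^1=0$. If $X$ is a fiber of a smooth projective family, let $H_{\fix}\subseteq H$ be the sub-Hodge structure of vectors with finite monodromy orbit.

\begin{theorem}\label{main}
Let $f:\cX\rightarrow S$ be a smooth projective morphism onto a smooth connected complex variety, and let $X$ be a very general fiber. For every $r$, and every sub-Hodge structure $N\subseteq H$ containing $H_{\ab}+H_{\fix}$, the image of the Abel--Jacobi map
$$\AJ:\Griff^r(X)\rightarrow J(H/N)$$
is a free abelian group.
\end{theorem}

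No assumption is made on the monodromy group, the Hodge numbers or the degenerations of the family. A version for proper varieties with arbitrary singularities is given in Theorem \ref{singular}.

\begin{corollary}\label{summand}
Let $\rho\leq\infty$ be the rank of this image. Then $\Griff^r(X)$, $\NS^r(X)$ and $\CH^r(X)$ have free direct summands of rank $\rho$. A cycle with nonzero image in $J(H/N)$ is divisible in $\NS^r(X)$ by only finitely many integers.

If $X$ is a very general deformation of any non-rigid Calabi--Yau threefold and $r=2$, or a very general cubic sevenfold and $r=4$, then one can take $N=0$, and $\rho=\infty$.
\end{corollary}

The subspace $H_{\ab}$ has to be removed, since algebraically trivial cycles form a divisible group. We do not know whether $H_{\fix}$ has to be removed, and we prove nothing about the kernel of $\AJ$. For the $p$-adic Abel--Jacobi map, however, no genericity is needed. Let $X$ be defined over a finitely generated field $k$ of characteristic $0$, for instance a number field, and put $H_p=H^{2r-1}(X_{\kb},\Q_p(r))$. The role of $H_{\ab}$ is played by the largest Galois stable subspace $N_p\subseteq H_p$ whose Hodge--Tate decomposition, for every embedding $\kb\rightarrow\bar{\Q}_p$, involves only twists $\C_p(n)$ with $n\geq 0$. For example, $N_p=0$ if $H_p$ is irreducible and $F^{r+1}H^{2r-1}_{\mathrm{dR}}(X)\neq 0$.

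\begin{theorem}\label{padic}
Let $X$ be a smooth projective variety over a finitely generated field $k$ of characteristic $0$. Let $p$ be any prime, and let $T$ be the image of $H^{2r-1}(X_{\kb},\Z_p(r))$ in $H_p/N_p$. The $p$-adic Abel--Jacobi map induces a homomorphism
$$\Griff^r(X_{\kb})\otimes\Z_p\rightarrow \varinjlim_{[k':k]<\infty}H^1(k',T),$$
whose image is the direct sum of a finite group and a free $\Z_p$-module.
\end{theorem}

We explain the difficulty in Theorem \ref{main}. A cycle on $X$ gives a normal function on some generically finite cover of $S$. On a fixed cover, the classes of these normal functions form a finitely generated group. But every normal function becomes divisible by $n$ on a further cover, so we must show that its $n$-th roots are almost never given by cycles. Two conjugate $n$-th roots differ by a torsion point. Hence the problem is to bound the torsion points which are Abel--Jacobi images.

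This reduction goes back to Bloch and Esnault. In \cite{BE,Scho,RS,To,Sca} it is applied to the torsion of $\CH^2(X)$, which the Merkurjev--Suslin theorem relates to Zariski locally trivial classes in $H^3(X,\Z/p)$. These classes are then bounded by means of a holomorphic $3$-form, good reduction at $p$, and specific information about the Galois action on the cohomology.

We do not control the torsion of the Chow group, and work with the Abel--Jacobi invariant itself. Let $\theta$ be the Hodge--Tate projection of $H_p\otimes\C_p$ onto the summands $H^{2r-1-j}(X,\Omega^j)\otimes\C_p(r-j)$ with $j>r$. These are coherent cohomology groups of degree at most $r-2$, so they do not change when a closed subset of codimension $r$ is removed. Using \cite{BMS,CK}, we show that this remains true integrally, up to a constant independent of the subset. It follows that $\theta$ is bounded on the Abel--Jacobi invariants of all cycles (Proposition \ref{bound}). Related purity arguments were used to bound the coniveau filtration by Hagihara \cite[Appendix]{Sa} and by Farb, Kisin and Wolfson \cite{FKW}. Theorem \ref{padic} follows quickly.

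Theorem \ref{main} needs a second idea, because $N_p$ is not known to come from a sub-Hodge structure, and because all primes must be treated at once. We show that the unipotent part of the monodromy of a finite set of cycles is a motive in the sense of Andr\'e \cite{A2} (Proposition \ref{motive}). This attaches motivated endomorphisms to each rational linear combination of the cycles. Their traces on $F^1$ are algebraic numbers which determine the combination. If the combination has the Abel--Jacobi invariant of an integral cycle, the bound on $\theta$ forces these traces to lie in a fixed fractional ideal of a number field.

\medskip
\noindent{\bf Notations.} Varieties need not be connected; smooth varieties are assumed to have pure dimension. A very general point is a point outside a suitable countable union of proper closed subvarieties. Over an algebraically closed field, $\CH^r(X)_{\hom}$ is the group of cycle classes which vanish in $H^{2r}(X,\Z_p(r))$ for all $p$. Galois cohomology is continuous cohomology. We write $C=\C_p$, with ring of integers $\OO_C$ and valuation $v_p$, normalized by $v_p(p)=1$.

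\section{Hodge--Tate projections of Abel--Jacobi classes}\label{local}

Let $X$ be a smooth projective variety over a field $k$ of characteristic $0$, and let $G=\Gal(\kb/k)$. Let $H_{\Z_p}\subseteq H_p$ be the image of $H^{2r-1}(X_{\kb},\Z_p(r))$. For a $p$-adic representation $M$ of $G$, integral or rational, put
$$\cJ(M)=\varinjlim_{G'}H^1(G',M),$$
where $G'$ runs through the open subgroups of $G$.

Let $z$ be a homologically trivial cycle of codimension $r$ on $X_{\kb}$, fixed by $G'$. Let $Z$ be its support and $U$ the complement of $Z$. By purity there is an exact sequence
$$0\rightarrow H^{2r-1}(X_{\kb},\Z_p(r))\rightarrow H^{2r-1}(U_{\kb},\Z_p(r))\rightarrow H^{2r}_Z(X_{\kb},\Z_p(r)).$$
Choose an element $e$ of the middle group which maps to the class of $z$. The cocycle
\begin{equation}\label{cocycle}
G'\rightarrow H_{\Z_p},\qquad g\mapsto ge-e
\end{equation}
defines the $p$-adic Abel--Jacobi map $a_p:\CH^r(X_{\kb})_{\hom}\rightarrow\cJ(H_{\Z_p})$. This map is $G$-equivariant and commutes with push-forward and extension of the base field \cite[\S 9]{Ja}.

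For the rest of this section the base field is a finite extension $K$ of $\Q_p$. We use Tate's theorem \cite[\S 3.3]{Ta}: for every finite extension $L$ of $K$,
\begin{equation}\label{tate}
H^0(G_L,C(n))=H^1(G_L,C(n))=0\qquad (n\neq 0).
\end{equation}
Let $V$ be a Hodge--Tate representation of $G_K$. Thus $V\otimes C=\bigoplus_n V_n$, where $V_n$ is a sum of copies of $C(n)$. Let
$$\theta:V\otimes C\rightarrow D(V):=\bigoplus_{n<0}V_n$$
be the projection. The functor $D$ is exact, and does not change under finite extension of $K$. For a $G_K$-stable lattice $T\subseteq V$ put $\Lambda(T)=\theta(T\otimes\OO_C)$. This is a finite free $\OO_C$-module which spans $D(V)$. By the Hodge--Tate decomposition \cite{Fa},
$$D(H_p)=\bigoplus_{j>r}H^{2r-1-j}(X,\Omega^j_X)\otimes_K C(r-j).$$

If $b:G_L\rightarrow T$ is a cocycle, then by (\ref{tate}) there is a unique $u\in D(V)$ such that $\theta(b(g))=gu-u$ for all $g\in G_L$. Sending $b$ to $u$ defines a $\Z_p$-linear map
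$$h:\cJ(T)\rightarrow D(V)/\Lambda(T),$$
functorial in $T$. For $\tau\in V$, the cocycle $g\mapsto g\tau-\tau$ takes values in $T$ on an open subgroup. We denote its class by $\kappa(\tau)\in\cJ(T)$. Clearly
\begin{equation}\label{kummer}
h(\kappa(\tau))=\theta(\tau) \bmod \Lambda(T).
\end{equation}
In particular $h$ is unbounded as soon as $D(V)\neq 0$. We will show that it is bounded on the classes of cycles.

Assume first that $X$ has a projective semistable (for example, smooth) model $\bX$ over $\OO_K$. Let $\omega^j$ be the locally free sheaf of relative logarithmic $j$-forms on $\bX$. Let $\fX$ be the $p$-adic completion of $\bX\otimes\OO_C$, and let $\mu$ be the morphism from the pro-\'etale site of its adic generic fiber to the \'etale site of $\fX$. Put
$$\cK=R\mu_*\widehat{\OO}^+,\qquad \varpi=\zeta_p-1.$$
We need two results from $p$-adic Hodge theory.

\begin{itemize}
\item[(H1)] The kernel and the cokernel of $H^n(X_{\Kb},\Z_p)\otimes\OO_C\rightarrow H^n(\fX,\cK)$ are killed by the maximal ideal of $\OO_C$. This is Scholze's theorem \cite[Theorem 5.1]{Sch}, after d\'evissage and passage to the limit.

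\item[(H2)] For each $j$ there is a natural exact sequence of sheaves
$$0\rightarrow\cT^j\rightarrow\cH^j(\cK)\rightarrow\cE^j\rightarrow 0.$$
Here $\varpi\cT^j=0$, and $\cE^j$ is the pull-back of $\omega^j$ to $\fX$, tensored with an $\OO_C$-lattice in $C(-j)$. Indeed, $\cH^j(L\eta_{\varpi}\cK)$ is the quotient of $\cH^j(\cK)$ by its $\varpi$-torsion, tensored with the ideal $(\varpi^j)$ \cite[Lemma 6.4]{BMS}. It is also the Breuil--Kisin twist $\Omega^j_{\fX,\log}\{-j\}$, by \cite[Theorem 8.3]{BMS} in the smooth case and \cite[Theorem 4.11]{CK} in general.
\end{itemize}

The group $G_K$ acts on $\fX$, and these maps are equivariant. For an open subset $\fU\subseteq\fX$ put
$$M(\fU)=H^{2r-1}(\fU,\tau^{>r}\cK)\otimes\Z_p(r).$$
Choose a nonzero $c_0\in\OO_K$ which kills the torsion of all the groups $H^a(\bX,\omega^j)$.

\begin{lemma}\label{lattice}
The natural map $H_p\otimes C\rightarrow M(\fX)[1/p]$ identifies its target with $D(H_p)$. The image of $M(\fX)$ in $D(H_p)$ is contained in $\varpi^{-r-2}c_0^{-r-1}\Lambda(H_{\Z_p})$.
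\end{lemma}

\begin{proof}
Consider the spectral sequence
$$E_2^{a,j}=H^a(\fX,\cH^j(\cK))\Rightarrow H^{a+j}(\fX,\cK),$$
and the corresponding ones for $\tau^{\leq r}\cK$ and $\tau^{>r}\cK$. We have $H^a(\fX,\cE^j)\cong H^a(\bX,\omega^j)\otimes\OO_C$ as $\OO_C$-modules. By (H2), the torsion of $E_2^{a,j}$ is killed by $\varpi c_0$, and
$$E_2^{a,j}[1/p]=H^a(X,\Omega^j_X)\otimes_K C(-j).$$
By (\ref{tate}) there are no nonzero equivariant $C$-linear maps between different twists. Hence all differentials vanish after inverting $p$. With (H1), this shows that $H_p\otimes C\rightarrow M(\fX)[1/p]$ is surjective. Its kernel is a successive extension of twists $C(n)$ with $n\geq0$, and its target is a successive extension of twists $C(n)$ with $n<0$. This proves the first claim.

It also shows that the cokernel of $H^{2r-1}(\fX,\cK)\rightarrow H^{2r-1}(\fX,\tau^{>r}\cK)$ is a torsion submodule of $H^{2r}(\fX,\tau^{\leq r}\cK)$. The latter group has a filtration with $r+1$ graded pieces. Each of them has the form $Z_\infty/B_\infty$, where $B_\infty\subseteq Z_\infty\subseteq E_2^{2r-j,j}$ and $B_\infty$ is torsion. So the torsion of each piece is killed by $\varpi c_0$, and the cokernel is killed by $(\varpi c_0)^{r+1}$. One more factor $\varpi$ accounts for (H1).
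\end{proof}

\begin{lemma}\label{purity}
Let $L$ be a finite extension of $K$, and let $Z\subseteq X_L$ be closed of codimension $\geq r$. Let $Y$ be the special fiber of its closure in $\bX\otimes\OO_L$, and let $\fU\subseteq\fX$ be the complement of the inverse image of $Y$. Then the kernel and the cokernel of $M(\fX)\rightarrow M(\fU)$ are killed by $\varpi^r$.
\end{lemma}

\begin{proof}
The closure of $Z$ is flat over $\OO_L$. Hence $Y$ has codimension $\geq r$ in $\bX\otimes\OO_L/p^n$, which is a Cohen--Macaulay scheme. The cohomology of $\omega^j$ on this scheme with supports in $Y$ therefore vanishes in degrees $<r$. This persists after the flat base change $\OO_L/p^n\rightarrow\OO_C/p^n$. Since $\cE^j=R\varprojlim\cE^j/p^n$, we obtain $H^a_Y(\fX,\cE^j)=0$ for $a<r$. By (H2), the group $H^a_Y(\fX,\cH^j(\cK))$ is killed by $\varpi$ for $a<r$.

For $m\leq 2r$, the group $H^m_Y(\fX,\tau^{>r}\cK)$ is filtered by subquotients of the groups $H^{m-j}_Y(\fX,\cH^j(\cK))$ with $r<j\leq m$. There are at most $r$ of these, and $m-j<r$ for each of them. Thus $H^m_Y(\fX,\tau^{>r}\cK)$ is killed by $\varpi^r$. The cases $m=2r-1$ and $m=2r$ give the lemma.
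\end{proof}

\begin{proposition}\label{bound}
Let $X$ be any smooth projective variety over $K$. There is a nonzero $c\in\OO_C$ such that
$$c\cdot h(a_p(z))=0\qquad\text{for all } z\in\CH^r(X_{\Kb})_{\hom}.$$
If $X$ has a smooth projective model whose Hodge cohomology groups are torsion free, one can take $c=\varpi^{2r+2}$.
\end{proposition}

\begin{proof}
Suppose first that $X$ has a model $\bX$ as above. Let $z$ be defined over $L$, let $Z$, $U$ and $e$ be as in (\ref{cocycle}), and let $\fU$ be as in Lemma \ref{purity}. The adic generic fiber of $\fU$ does not meet $Z$. Hence there is a commutative square of $G_L$-modules
$$
\begin{CD}
H^{2r-1}(X_{\Kb},\Z_p(r)) @>>> H^{2r-1}(U_{\Kb},\Z_p(r))\\
@VVV @VVV\\
M(\fX) @>>> M(\fU).
\end{CD}
$$
By the two lemmas, $M(\fU)[1/p]=M(\fX)[1/p]=D(H_p)$. Let $u\in D(H_p)$ be the image of $e$. Then $\theta(ge-e)=gu-u$ for $g\in G_L$, so $u$ represents $h(a_p(z))$. By Lemma \ref{purity}, $\varpi^ru$ lies in the image of $M(\fX)$. By Lemma \ref{lattice}, $cu\in\Lambda(H_{\Z_p})$ for $c=\varpi^{2r+2}c_0^{r+1}$. Taking $c_0=1$ gives the last assertion.

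In general we may enlarge $K$ and assume that $X$ is geometrically connected. By de Jong's theorem \cite[Theorem 6.5]{dJ}, after enlarging $K$ again there is an alteration $\varphi:X'\rightarrow X$ such that $X'$ has a projective semistable model. By functoriality,
$$\deg(\varphi)\,h(a_p(z))=h(a_p(\varphi_*\varphi^*z))=\varphi_*h(a_p(\varphi^*z)).$$
If $c'$ is a constant for $X'$, then $c=\deg(\varphi)c'$ is a constant for $X$.
\end{proof}

\section{The $p$-adic Abel--Jacobi image}\label{global}

Let $k$ be a finitely generated field of characteristic $0$, and let $X$ be a smooth projective variety over $k$. Let $V$ be any quotient of the $G$-module $H_p$, and let $T\subseteq V$ be the image of $H_{\Z_p}$. Since $V$ is pure of weight $-1$ \cite{DW}, no open subgroup of $G$ fixes a nonzero vector. Defining $\kappa$ as before, we get an exact sequence
$$0\rightarrow V/T\overset{\kappa}{\rightarrow}\cJ(T)\rightarrow\cJ(V).$$
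Let $I_p\subseteq\cJ(T)$ be the $\Z_p$-submodule generated by the classes $a_p(z)$ for $z\in\CH^r(X_{\kb})_{\hom}$. It is stable under $G$. Its torsion submodule is $T^+/T$, where
$$T^+:=\{\tau\in V \ | \ \kappa(\tau)\in I_p\}.$$

Let $\sigma:\kb\rightarrow\bar{\Q}_p$ be an embedding. The field $\sigma(k)$ lies in a finite extension $K$ of $\Q_p$, and $\sigma$ induces a homomorphism $G_K\rightarrow G$. We write $D_\sigma$, $\theta_\sigma$, $\Lambda_\sigma$ for the resulting objects of Section \ref{local}, and $c_\sigma$ for a constant given by Proposition \ref{bound} for $X\otimes_{k,\sigma}K$. None of these, nor $I_p$ or $T^+$, changes if $k$ is replaced by a finite extension.

\begin{lemma}\label{torsion}
For every $\sigma$ we have $\theta_\sigma(T^+)\subseteq c_\sigma^{-1}\Lambda_\sigma(T)$.
\end{lemma}

\begin{proof}
Restrict classes to open subgroups of $G_K$ and apply $h$. By Proposition \ref{bound} and the functoriality of $h$, the image of $I_p$ is killed by $c_\sigma$. Now use (\ref{kummer}).
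\end{proof}

The next lemma is a form of the descent argument of Bloch and Esnault \cite[\S 4]{BE}.

\begin{lemma}\label{descent}
Let $b:G\rightarrow V$ be a cocycle whose class in $\cJ(V)$ lies in the image of $I_p$. Then $b$ is cohomologous to a cocycle with values in $T^+$.
\end{lemma}

\begin{proof}
Let $w\in I_p$ map to the class of $b$. After changing $b$ by a coboundary, we may assume that its restriction to some open normal subgroup $G'$ takes values in $T$ and represents $w$. The cocycle relation gives
\begin{equation}\label{conjugate}
g\,b(g^{-1}g'g)-b(g')=g'b(g)-b(g)\qquad (g,g'\in G).
\end{equation}
Letting $g'$ run through $G'$, we find $\kappa(b(g))=gw-w\in I_p$. Thus $b(g)\in T^+$.
\end{proof}

\begin{lemma}\label{primes}
Let $E\subseteq\kb$ be a number field. Every finite place $\lambda$ of $E$ is induced by an embedding $\sigma:\kb\rightarrow\bar{\Q}_p$. For all but finitely many $\lambda$, one can choose $\sigma$ and $c_\sigma$ so that $v_p(c_\sigma)<1$.
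\end{lemma}

\begin{proof}
The first claim holds because $\bar{\Q}_p$ has infinite transcendence degree. For the second, we may assume $E\subseteq k$. Choose a domain $A$ with fraction field $k$, \'etale over a polynomial ring $\OO_E[t_1,\ldots,t_m]$, over which $X$ has a smooth projective model with free Hodge cohomology. The formation of this cohomology then commutes with base change.

For almost all $\lambda$ there is a closed point $x\in\Spec A$ above $\lambda$. Let $K$ be the unramified extension of $E_\lambda$ whose residue field is that of $x$. Lift the values $t_i(x)$ to elements of $\OO_K$ which are algebraically independent over $E$. By Hensel's lemma, the resulting embedding $\OO_E[t_1,\ldots,t_m]\rightarrow\OO_K$ extends to $A$. The extension is injective, since $A$ is a domain algebraic over the polynomial ring. Extend it to an embedding $\sigma$ of $\kb$. The last assertion of Proposition \ref{bound} applies, and gives $v_p(c_\sigma)=(2r+2)/(p-1)$. This is less than $1$ for $p>2r+3$.
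\end{proof}

We record two elementary facts. The first is Pontryagin's criterion.

\begin{lemma}\label{free}
\begin{itemize}
\item[(i)] Let $A$ be $\Z$ or $\Z_p$, and let $I$ be a countably generated $A$-submodule of a vector space over the fraction field of $A$. If $I\cap W$ is finitely generated for every subspace $W$ spanned by finitely many elements of $I$, then $I$ is free.
\item[(ii)] Let $I$ be a free subgroup of a $\Q$-vector space. Then the sum of $I$ and a finitely generated subgroup is free. So is the image of $I$ under a linear map with finite dimensional kernel.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), let $W_n$ be the span of the first $n$ generators. Each $I\cap W_n$ is a direct summand of $I\cap W_{n+1}$ with free complement, since the quotient is finitely generated and torsion free.

For (ii), let $W$ be the span of the finitely generated subgroup, respectively the kernel. Split a basis of $I$ to write $I=I'\oplus I''$, where $I'$ has finite rank and its span contains $W\cap\Q I$. The group in question is then the direct sum of $I''$ and a finitely generated torsion free group.
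\end{proof}

\begin{proof}[Proof of Theorem \ref{padic}]
The intersection of the kernels of all the maps $\theta_\sigma:H_p\rightarrow D_\sigma(H_p)$ is stable under $G$, since $G$ permutes the embeddings $\sigma$. It is therefore equal to $N_p$. Take $V=H_p/N_p$. Then $D_\sigma(V)=D_\sigma(H_p)$, and $V$ injects into the sum of finitely many of the spaces $D_\sigma(V)$. The lattices $\Lambda_\sigma(T)$ in these spaces define a norm on $V$. By Lemma \ref{torsion}, $T^+$ is bounded for this norm, so it is a lattice. Hence the torsion submodule $T^+/T$ of $I_p$ is finite.

Let $\bar I_p$ be the image of $I_p$ in $\cJ(V)$. It is countably generated, because $\kb$ is countable. Let $W\subseteq\cJ(V)$ be a finite dimensional subspace. After a finite extension of $k$, it is the image of a finite dimensional space $\widetilde W$ of cocycles $G\rightarrow V$, which we may take to contain the coboundaries. The cocycles in $\widetilde W$ with values in $T^+$ are bounded for the supremum norm, so they form a finitely generated $\Z_p$-module. By Lemma \ref{descent} its image contains $\bar I_p\cap W$. Thus $\bar I_p$ is free by Lemma \ref{free}, and $I_p\cong T^+/T\oplus\bar I_p$.

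Finally, the algebraically trivial cycles form a divisible group, so their image in $I_p$ is zero.
\end{proof}

\section{The motive of a normal function}\label{motives}

We use Andr\'e's category of motives for motivated correspondences \cite{A2}. Its morphisms are obtained from algebraic correspondences and the inverses of the hard Lefschetz isomorphisms. We call a subspace of Betti cohomology, or a linear map, {\it motivated} if it is the realization of a submotive, or of a morphism of motives. We need the following facts.

\begin{itemize}
\item[(M1)] Motives over $\C$ form a semisimple Tannakian category, and the Betti realization is an exact faithful tensor functor to Hodge structures \cite[Th\'eor\`eme 0.4]{A2}.

\item[(M2)] If $X$ is defined over $k\subseteq\C$, every motivated endomorphism of $H$ is defined over a finite extension of $k$ \cite[\S 2.5]{A2}. In particular, it commutes with an open subgroup of $G$ on all the spaces $H_p=H\otimes\Q_p$, and it acts on the algebraic de Rham cohomology of $X_{\kb}$.

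\item[(M3)] The \'etale and de Rham realizations of a motivated map correspond under the $p$-adic comparison isomorphism \cite[\S 2.5]{A2}. This is a consequence of the compatibility of that isomorphism with products, Poincar\'e duality and cycle classes; see for instance \cite[Proposition 3.20]{BS}.
\end{itemize}

Let $V$ be the quotient of $H$ by a motivated subspace. For a motivated endomorphism $\phi$ of $V$, put
$$t(\phi)=\tr(\phi\ |\ F^1V_{\C}).$$
This is a sum of eigenvalues of a rational matrix, and it is $\Q$-linear in $\phi$. Hence $t$ takes its values in a number field $E\subseteq\C$.

\begin{lemma}\label{trace}
Assume $X$ is defined over a finitely generated field $k\subseteq\C$, and let $\sigma:\kb\rightarrow\bar{\Q}_p$ be an embedding. Then $\phi$ acts on $D_\sigma(V\otimes\Q_p)$, compatibly with $\theta_\sigma$, and its trace on this space is $\sigma(t(\phi))$.
\end{lemma}

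\begin{proof}
By (M1), $V$ is a direct summand of $H$. By (M2) we may assume that $V$ and $\phi$ are defined over $k$. Then $\phi$ is $G$-equivariant, and $t(\phi)$ is its trace on the $k$-vector space $F^1V_{\mathrm{dR}}$. By (M3), the graded comparison isomorphism
$$D_\sigma(V\otimes\Q_p)\cong\bigoplus_{a\geq1}\operatorname{gr}^a_FV_{\mathrm{dR}}\otimes_{k,\sigma}C(-a)$$
commutes with $\phi$.
\end{proof}

Now let $f:\cX\rightarrow S$ be smooth and projective of relative dimension $d$, with $S$ smooth, connected and quasi-projective over $\C$. Let $X$ be the fiber over a point $s$, and put $\pi=\pi_1(S,s)$. By Deligne's theorem \cite[4.2.6]{DII}, $H$ is a semisimple $\pi$-module. Let
$$R\subseteq\Z[\pi]$$
be the ideal of elements which have augmentation zero and act as zero on $H$. We extend cocycles on $\pi$ additively to $\Z[\pi]$.

\begin{lemma}\label{evaluation}
Let $W$ be a $\Q[\pi]$-module killed by $R$, and let $b:\pi\rightarrow W$ be a cocycle. The restriction of $b$ to $R$ depends only on the class of $b$ in $H^1(\pi,W)$, and $b(R)$ is stable under $\pi$. The class of $b$ is zero if and only if $b(R)=0$.
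\end{lemma}

\begin{proof}
Form the extension $W\oplus\Q e$, with $\gamma e=e+b(\gamma)$ for $\gamma\in\pi$. For $a\in R$ we have $b(a)=ae$, and this does not change if an element of $W$ is added to $e$. The first two claims follow. If $b(R)=0$, the extension is a module over $\Q[\pi]/\Q R$. This algebra acts faithfully on the semisimple module $H\oplus\Q$. Hence it is semisimple, and the extension splits.
\end{proof}

By the Leray spectral sequence, a class $\xi\in H^{2r}(\cX,\Q(r))$ which vanishes on the fibers defines an element
$$\nu(\xi)\in H^1(S,R^{2r-1}f_*\Q(r))=H^1(\pi,H).$$
If $\xi$ is the class of a cycle $z$, this is the class of its normal function, and we write $\nu(z)$. Let $z_1,\ldots,z_n$ be such cycles. Choose a cocycle $b:\pi\rightarrow H^n$ representing $(\nu(z_1),\ldots,\nu(z_n))$, and put
$$\fu(z_1,\ldots,z_n)=\Q\cdot b(R)\subseteq H^n.$$
By Lemma \ref{evaluation}, a $\pi$-linear map from $H^n$ to a quotient of $H$ kills the class of $b$ if and only if it kills this subspace. The next result is in the spirit of Andr\'e's theorems on monodromy groups \cite{A1}, \cite[\S 5]{A2}.

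\begin{proposition}\label{motive}
The subspaces $H^{\pi}\subseteq H$ and $\fu=\fu(z_1,\ldots,z_n)\subseteq H^n$ are motivated.
\end{proposition}

\begin{proof}
Let $\bar\cX$ be a smooth projective compactification of $\cX$. By the global invariant cycle theorem \cite[4.1.1]{DII}, $H^\pi$ is the image of $H^{2r-1}(\bar\cX,\Q(r))$. So it is motivated.

For $\fu$ we may assume $\dim S>0$. By the Lefschetz theorem there is a smooth connected affine curve $B\rightarrow S$ which induces a surjection on fundamental groups. Then $H^1(S,-)\rightarrow H^1(B,-)$ is injective on local systems, and $H^2(B,-)=0$. Hence, for a class $\xi$ as above,
\begin{equation}\label{curve}
\nu(\xi)=0\quad\Longleftrightarrow\quad \xi|_{\cX_B}=0.
\end{equation}
Let $\cY=\cX\times_S\cX$. Choose smooth projective compactifications $\bar\cY$ and $\bar\cX_B$, with strict normal crossing boundaries, such that the natural maps extend to $p_1,p_2:\bar\cY\rightarrow\bar\cX$ and $\iota:\bar\cX_B\rightarrow\bar\cX$. Let $\bar z_i$ be the closure of $z_i$ in $\bar\cX$. Put $P=H^{2d}(\bar\cY,\Q(d))^n$, and consider the motivated maps
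$$\alpha:P\rightarrow\Hom(H^n,H),\qquad \beta:P\rightarrow H^{2r}(\bar\cX_B,\Q(r)).$$
Here $\alpha$ is given by the action on $H$ of the restrictions to $X\times X$, and
$$\beta(\eta_1,\ldots,\eta_n)=\iota^*\sum_i p_{2*}(\eta_i\cup p_1^*[\bar z_i]).$$
By the global invariant cycle theorem for $\cY$, the image of $\alpha$ is $\Hom_\pi(H^n,H)$.

Let $P_0$ be the space of all $\eta\in P$ such that $\beta(\eta)$ vanishes on $\cX_B$. The kernel of the restriction from $\bar\cX_B$ to $\cX_B$ is the sum of the Gysin images of the boundary components \cite[8.2.8]{DIII}. Thus $P_0$ is motivated.

Each $\eta_i$ defines an endomorphism of $Rf_*\Q$, so it acts on the Leray spectral sequence. Therefore the restriction $\xi$ of $\sum p_{2*}(\eta_i\cup p_1^*[\bar z_i])$ to $\cX$ vanishes on the fibers, and $\nu(\xi)$ is the class of $\alpha(\eta)\circ b$. By (\ref{curve}) and Lemma \ref{evaluation},
$$\alpha(P_0)=\{\phi\in\Hom_\pi(H^n,H)\ |\ \phi(\fu)=0\}.$$
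By semisimplicity, the $\pi$-module $H^n/\fu$ embeds in $H^n$. Hence $\fu$ is the kernel of the evaluation map $H^n\rightarrow\Hom(\alpha(P_0),H)$, and this map is motivated.
\end{proof}

\section{Cycles on very general varieties}

Let $f:\cX\rightarrow S$ be as in Theorem \ref{main}. We may assume that $S$ is affine. Choose a finitely generated field $k_0\subseteq\C$ over which $f$ is defined, and put $\mathbb H=R^{2r-1}f_*\Q(r)$. A very general point $s\in S$ has the following properties.

\begin{itemize}
\item[(a)] The point $s$ is generic over $\kb_0$. Thus it embeds $k=k_0(S)$ in $\C$, and the fiber $X$ over $s$ is defined over $k$.

\item[(b)] Every sub-Hodge structure of $H$ is the fiber of a subvariation of $\mathbb H$ on a finite \'etale cover of $S$. This holds at Hodge generic points \cite[Lemma 4]{A1}.

\item[(c)] Let $S'\rightarrow S$ be \'etale with $S'$ connected, and let $z$ be a family of homologically trivial codimension $r$ cycles over $S'$, both defined over $\kb_0$. Let $\mathbb N$ be a subvariation of $\mathbb H$ on $S'$. If the normal function of $z$ in the intermediate Jacobians of $\mathbb H/\mathbb N$ is torsion at a point above $s$, then it is a torsion section.
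\end{itemize}

For (c), note that there are only countably many triples $(S',z,\mathbb N)$. The zero locus of each multiple of the normal function is a closed analytic subset, and is in fact algebraic \cite{BP}.

We fix such a point $s$. To {\it localize} will mean to replace $(S,s)$ by a connected affine \'etale neighborhood defined over $\kb_0$, and $k_0$ by a finite extension. This preserves (a)--(c) and $H_{\fix}$, and it replaces $k$ by a finite extension, which can be taken arbitrarily large.

After localizing, a given homologically trivial cycle $z$ on $X_{\kb}$ extends to a family of cycles over $S$. We can arrange that the complement of its support is the complement of a relative normal crossing divisor in a smooth projective $S$-scheme. We then say that $z$ is {\it spread out}. In this case we can choose the element $e$ of (\ref{cocycle}) in the Betti cohomology $H^{2r-1}(U,\Z(r))$. The cocycle $\gamma\mapsto\gamma e-e$ on $\pi$ then represents $\nu(z)$, up to a universal sign which plays no role; compare \cite[Lemma 9.4]{Ja}. The normal subgroup
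$$\Gamma=\Gal(\kb/k\kb_0)\subseteq G$$
maps onto the profinite completion $\hat\pi$. By the comparison theorem, it acts on $H^{2r-1}(U,\Z(r))\otimes\Z_p$ through this quotient, by the continuous extension of the monodromy action.

Let $N$ be as in Theorem \ref{main}. Let $N_0$ be the largest motivated subspace of $H$ contained in $N$, and put
$$V=H/N_0,\qquad V_p=V\otimes\Q_p.$$
We localize so that $N$ and $N_0$ are fibers of subvariations, all the $V_p$ are $G$-modules, and $H_{\fix}=H^\pi$. We need two more lemmas.

\begin{lemma}\label{quotient}
We have $V^\pi=0$ and $(H/N)^\pi=0$, also after further localization. Every nonzero motivated subspace $W\subseteq V$ satisfies $F^1W_{\C}\neq0$.
\end{lemma}

\begin{proof}
By Proposition \ref{motive}, $H_{\fix}$ is motivated, so it is contained in $N_0$. The first claim follows from the semisimplicity of the monodromy. By (M1), $W$ lifts isomorphically to a motivated subspace of $H$. If $F^1W_{\C}=0$, this lift is contained in $H_{\ab}\subseteq N$, hence in $N_0$. Then $W=0$.
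\end{proof}

\begin{lemma}\label{kernels}
Let $z$ be a homologically trivial cycle on $X_{\kb}$ which is spread out. The following statements are equivalent.
\begin{itemize}
\item[(i)] $\AJ(z)=0$ in $J(H/N)$.
\item[(ii)] $\nu(z)=0$ in $H^1(\pi,V)$.
\end{itemize}
They imply that $a_p(z)=0$ in $\cJ(V_p)$ for every $p$.
\end{lemma}

\begin{proof}
The space $\fu(z)$ is motivated, so it lies in $N$ if and only if it lies in $N_0$. By Lemma \ref{evaluation}, (ii) is therefore equivalent to the vanishing of $\nu(z)$ in $H^1(\pi,H/N)$. The normal function of $z$ defines an extension of admissible variations of mixed Hodge structure
$$0\rightarrow\mathbb H/\mathbb N\rightarrow\mathbb E\rightarrow\Q\rightarrow0.$$
Its fiber at $s$ has class $\AJ(z)$, and the underlying extension of local systems has class $\nu(z)$. If (i) holds, the normal function is a torsion section by (c), and (ii) follows. If (ii) holds, the map $\mathbb E_s^\pi\rightarrow\Q$ is bijective, because $(H/N)^\pi=0$. By the theorem of the fixed part \cite[Proposition 4.19]{SZ}, \cite{A1}, $\mathbb E_s^\pi$ is a mixed Hodge substructure of $\mathbb E_s$. It splits the extension at $s$, which proves (i).

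Assume (ii), and let $b:G\rightarrow V_p$ be the cocycle (\ref{cocycle}). Its restriction to $\Gamma$ factors through $\hat\pi$, and is a coboundary on $\pi$. By continuity we may change $b$ by a coboundary so that it vanishes on $\Gamma$. Then (\ref{conjugate}), with $g'\in\Gamma$, shows that $b$ takes values in $V_p^\Gamma=V^\pi\otimes\Q_p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $I\subseteq J(H/N)$ be the Abel--Jacobi image. Algebraically trivial cycles map to zero, since $H_{\ab}\subseteq N$. Every cycle on $X$ is algebraically equivalent to one defined over $\kb$. Hence $I$ is the image of the countable group $\CH^r(X_{\kb})_{\hom}$. Let $z_1,\ldots,z_n$ be cycles in this group whose images in $J(H/N)$ are linearly independent. By Lemma \ref{free}(i), it suffices to prove that the group
$$M=\Big\{x\in\Q^n\ \Big|\ \sum_i x_i\AJ(z_i)\in I\Big\}$$
is finitely generated.

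Localize so that all the $z_i$ are spread out. From now on $\pi$, $R$ and $G$ refer to this base. Let $b_i:\pi\rightarrow V$ and $\tilde b_i:G\rightarrow V_p$ be the cocycles of $z_i$, both defined by the same Betti class $e_i$. Put
$$\fu_{\Z}=(b_1,\ldots,b_n)(R)\subseteq V^n,\qquad \fu=\Q\cdot\fu_{\Z}.$$
The space $\fu$ is the image of $\fu(z_1,\ldots,z_n)$, so it is motivated. We regard $x\in\Q^n$ as the motivated map $V^n\rightarrow V$, $(v_i)\mapsto\sum x_iv_i$.

Let $T\subseteq V$ be the image of $H^{2r-1}(X,\Z(r))$. Choose a basis $\psi_1,\ldots,\psi_m$ of the $\Q$-vector space of motivated maps $V\rightarrow\fu$, scaled so that $\psi_j(T)\subseteq\fu_{\Z}$. With $t$ and $E$ as in Section \ref{motives}, define a $\Q$-linear map
$$\Phi:\Q^n\rightarrow E^m,\qquad \Phi(x)=\big(t(x\psi_1),\ldots,t(x\psi_m)\big).$$

We first show that $\Phi$ is injective. Let $x\neq0$. By Lemma \ref{kernels}, applied to an integral multiple of $\sum x_iz_i$, the class of $\sum x_ib_i$ is nonzero. So $W=x(\fu)$ is nonzero by Lemma \ref{evaluation}. By (M1) there are a motivated projection $V\rightarrow W$ and a motivated section of $x:\fu\rightarrow W$. Let $\psi:V\rightarrow\fu$ be their composition. Then $x\psi$ is a projector with image $W$, and
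$$t(x\psi)=\dim F^1W_{\C}>0$$
by Lemma \ref{quotient}. Since $\psi$ is a linear combination of the $\psi_j$, we get $\Phi(x)\neq0$.

Next we bound the denominators of $\Phi$ on $M$. Fix a prime $p$, and apply Section \ref{global} to $V_p$ and its lattice $T_p=T\otimes\Z_p$. We claim that
\begin{equation}\label{inclusion}
x(\fu_{\Z})\subseteq T_p^+\qquad\text{for all } x\in M.
\end{equation}
Choose $w\in\CH^r(X_{\kb})_{\hom}$ with $\AJ(w)=\sum x_i\AJ(z_i)$, and let $q$ be a common denominator of the $x_i$. The cycle $qw-\sum qx_iz_i$ has image zero in $J(H/N)$. By Lemma \ref{kernels}, applied over a further localization, it has image zero in $\cJ(V_p)$. This group does not depend on the localization. Thus the cocycle $\sum x_i\tilde b_i$ on $G$ has the same class in $\cJ(V_p)$ as $w$. By Lemma \ref{descent} there is a $v\in V_p$ such that
$$\sum_i x_i\tilde b_i(g)+gv-v\in T_p^+\qquad\text{for all } g\in G.$$
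Given $\gamma\in\pi$, take for $g$ an element of $\Gamma$ with the same image in $\hat\pi$. We find $\sum x_ib_i(\gamma)+\gamma v-v\in T_p^+$. Coboundaries vanish on $R$, so $\sum x_ib_i(a)\in T_p^+$ for all $a\in R$. This is (\ref{inclusion}).

Let $x\in M$ and $\phi=x\psi_j$. By (\ref{inclusion}) we have $\phi(T)\subseteq T_p^+$. The lattice $\Lambda_\sigma(T_p)$ is generated over $\OO_C$ by $\theta_\sigma(T)$. So Lemma \ref{torsion} shows that $c_\sigma\phi$ preserves $\Lambda_\sigma(T_p)$, and therefore has integral trace on $D_\sigma(V_p)$. By Lemma \ref{trace},
\begin{equation}\label{valuation}
v_p\big(\sigma(t(\phi))\big)\geq -v_p(c_\sigma)
\end{equation}
for every prime $p$ and every embedding $\sigma:\kb\rightarrow\bar{\Q}_p$.

For each finite place $\lambda$ of $E$, choose $\sigma$ as in Lemma \ref{primes}. Then (\ref{valuation}) bounds the valuation of $t(\phi)$ at $\lambda$ from below, independently of $x$. Almost all $\lambda$ are unramified and satisfy $v_p(c_\sigma)<1$. For these the left side of (\ref{valuation}) is an integer or $\infty$, so it is $\geq0$. Hence there is a fractional ideal $\mathfrak a$ of $E$ such that $\Phi(M)\subseteq\mathfrak a^{\oplus m}$. Since $\Phi$ is injective, $M$ is finitely generated.
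\end{proof}

\begin{proof}[Proof of Corollary \ref{summand}]
The surjection of $\Griff^r(X)$ onto the free group $I$ splits. Since $J(H/N)$ is divisible, $\AJ$ extends to a homomorphism $\NS^r(X)\rightarrow J(H/N)$. The quotient $\NS^r(X)/\Griff^r(X)$ is finitely generated, so the image of this extension is free by Lemma \ref{free}(ii). It contains $I$, and it is a quotient of $\CH^r(X)$ as well. This proves the first two assertions.

A Calabi--Yau threefold is understood to have trivial canonical bundle and $H^2(X,\OO_X)=0$. Suppose $H^1(X,T_X)\neq0$, and let $X$ be very general in a locally complete family. The holomorphic $3$-form and its first derivatives span $F^2H^3(X,\C)$. By (b), $H_{\ab}$ is locally the fiber of a subvariation, and this subvariation is orthogonal to the $3$-form. So $H_{\ab}$ is orthogonal to $F^2H^3(X,\C)$ and to its conjugate, and $H_{\ab}=0$. The line $H^{3,0}$ is not constant, so $H_{\fix}$ has level $\leq1$, and it vanishes too. The Abel--Jacobi image has infinite rank by Voisin's theorem \cite{Vo}.

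For cubic sevenfolds the monodromy group is Zariski dense in the symplectic group \cite[5.10]{DW}. Hence $H_{\fix}=0$, and $H$ is a simple Hodge structure by (b). As $h^{5,2}=1$, we have $H_{\ab}=0$. The Abel--Jacobi image has infinite rank by Albano and Collino \cite{AC}.
\end{proof}

We conclude with singular varieties. Let $X$ be a very general fiber of an arbitrary proper morphism onto $S$, and let $l\geq0$. The mixed Hodge structure $H'=H_{2l+1}(X,\Q(-l))$ has weights $\geq-1$, and the fundamental group of a dense open subset of $S$ acts on it. Let $W=W_{-1}H'$, and define $W_{\ab}$ and $W_{\fix}$ as before. There is an Abel--Jacobi map $\CH_l(X)_{\hom}\rightarrow\Ext^1_{\mathrm{MHS}}(\Q,H')$, compatible with push-forward \cite[\S 9]{Ja}.

\begin{theorem}\label{singular}
The image of $\CH_l(X)_{\hom}$ in $\Ext^1_{\mathrm{MHS}}(\Q,H'/(W_{\ab}+W_{\fix}))$ is a free abelian group.
\end{theorem}

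\begin{proof}
By Chow's lemma, resolution of singularities and induction on the dimension, there is a smooth projective $X_0$ with a morphism $\varphi:X_0\rightarrow X$ such that every irreducible subvariety of $X$ is the birational image of a subvariety of $X_0$. Multiplying the components by projective spaces, we may assume that $X_0$ has pure dimension $d>l$. We make this construction on the geometric generic fiber, and extend it over an \'etale $S$-scheme. Then $X_0$ is a very general fiber of a smooth projective family.

Put $r=d-l$ and $H=H^{2r-1}(X_0,\Q(r))$. The map $\varphi_*:H\rightarrow H'$ commutes with monodromy and has image $W$, by the dual of \cite[8.2.5]{DIII}. By semisimplicity, $W_{\ab}+W_{\fix}$ is the image of $H_{\ab}+H_{\fix}$; in particular it is a sub-Hodge structure. Let $N\subseteq H$ be its inverse image. By Theorem \ref{main}, the image of $\CH^r(X_0)_{\hom}$ in $J(H/N)$ is free. The kernel of
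$$J(H/N)\rightarrow\Ext^1_{\mathrm{MHS}}(\Q,H'/(W_{\ab}+W_{\fix}))$$
is a quotient of $\Hom_{\mathrm{MHS}}(\Q,H'/W)$, so it is finite dimensional. Moreover $\varphi_*:\CH^r(X_0)\rightarrow\CH_l(X)$ is surjective, so $\CH_l(X)_{\hom}/\varphi_*\CH^r(X_0)_{\hom}$ is finitely generated. The theorem now follows from Lemma \ref{free}(ii).
\end{proof}

\end{document}
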